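\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title[A Lower Bound on the Coarsening Rate]{A Lower Bound on the Coarsening Rate in the Allen--Cahn and Uniaxial Landau--de Gennes Theories of Phase Ordering}
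\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Allen--Cahn equation on $\R^{d}$, $d\geq 2$, with independent and identically distributed random initial values. It governs uniaxial Landau--de Gennes profiles of fixed director at the isotropic-nematic transition temperature. When the data favour neither phase, we prove that the correlation length obeys the lower bound in the Lifshitz--Allen--Cahn growth law up to logarithms, namely
\begin{equation*}
L(t)\geq t^{\frac{1}{2}}(\log t)^{-\gamma}
\end{equation*}
for all large $t$ outside a set of density zero. We deduce that an arbitrarily small bias in the data makes the solution converge almost surely to the favoured phase. The law of the data is held fixed as $t\rightarrow\infty$, and no weak-noise or sharp-interface limit is taken.
\end{abstract}
\maketitle

\section{Introduction}

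A disordered material which is suddenly brought to a temperature where two phases have equal free energy breaks up into a fine mixture of domains. Surface tension then removes the smaller domains, and the mixture coarsens. \textsc{Lifshitz} \cite{Lif} and \textsc{Allen and Cahn} \cite{AC} argued that for a non-conserved order parameter the typical domain size $L(t)$ grows like $t^{1/2}$. This growth law is the quantitative core of the dynamic scaling hypothesis, for which we refer to the review of \textsc{Bray} \cite{Bray}.

\textsc{Kirr, Wilkinson and Zarnescu} \cite{KWZ} formulated the scaling hypothesis for nematic liquid crystals in terms of a correlation function averaged over initial data. They proved that it approaches $\exp(-|r|^{2}/8t)$ for generic data which are small and decay at infinity. Those solutions relax to the isotropic state without forming domains, and the authors ask what happens when domains are present. In this article we consider the situation for which the growth law was proposed: a statistically homogeneous mixture which fills the whole space.

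The basic obstacle is that a lower bound on $L(t)$ is false for individual solutions. There are periodic equilibria which never coarsen, and patterns of parallel stripes move exponentially slowly (\textsc{Carr and Pego} \cite{CP}). Deterministic arguments, such as that of \textsc{Kohn and Otto} \cite{KO} for conserved dynamics, therefore bound the coarsening rate only from above. For random data, \textsc{Hairer, L\^{e} and Rosati} \cite{HLR} showed that, in a limit of weak and rapidly mixing noise, the Allen--Cahn equation produces interfaces along the nodal set of a Gaussian field, which then move by mean curvature on a time scale comparable to that of their formation. Other scaling limits of the data are treated by \textsc{Gabriel, Rosati and Zygouras} \cite{GRZ} and by \textsc{Piernot and Ying} \cite{PY}. The behaviour as $t\rightarrow\infty$ is described in \cite{HLR} as lying beyond rigorous analysis, and we know of no earlier power-law lower bound for this equation with a fixed ensemble of independent initial values.

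\subsection{The Order Parameter}
The Landau--de Gennes flow for a symmetric traceless $3\times 3$ matrix field $Q$ is
\begin{equation*}
\partial_{t}Q=\Delta Q-aQ+b\left(Q^{2}-\tfrac{1}{3}\tr(Q^{2})I\right)-c\tr(Q^{2})Q,\qquad a,b,c>0.
\end{equation*}
As noted in \cite{KWZ}, it preserves the uniaxial form $Q=\mathrm{diag}(\lambda,\lambda,-2\lambda)$, with $\partial_{t}\lambda=\Delta\lambda-a\lambda-b\lambda^{2}-6c\lambda^{3}$. The isotropic and nematic phases have equal energy when $b^{2}=27ac$. In that case we set $\lambda=-\frac{b}{18c}(1+u)$ and rescale space and time to obtain the Allen--Cahn equation
\begin{equation}\label{AC}
\partial_{t}u=\Delta u+2u(1-u^{2}).
\end{equation}
The value $u=-1$ is the isotropic phase and $u=1$ is the nematic phase. We study \eqref{AC} on $\R^{d}$ for every $d\geq 2$. Its energy density is
\begin{equation*}
e:=\tfrac{1}{2}|\nabla u|^{2}+\tfrac{1}{2}(1-u^{2})^{2}.
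\end{equation*}

\subsection{Disordered Data and the Correlation Length}
Fix $0<\bar{\xi}<1$. Let $(\xi_{k})_{k\in\Z^{d}}$ be independent random variables with a common density which is bounded, even and supported in $[-\bar{\xi},\bar{\xi}]$. The uniform distribution is the standard example. We take
\begin{equation}\label{data}
u(x,0)=h+\xi_{k}\qquad\text{for}\quad x\in k+[-\tfrac{1}{2},\tfrac{1}{2})^{d},
\end{equation}
where $h\in\R$ is the \emph{bias}. For a random field $f$ whose law is invariant under $\Z^{d}$, we write $\langle f\rangle:=\E\int_{[0,1]^{d}}f\,dx$.

When $h=0$ we have $\E u=0$, and we define the correlation function and the correlation length by
\begin{equation*}
\cC(r,t):=\frac{\langle u(\cdot+r,t)\,u(\cdot,t)\rangle}{\langle u(\cdot,t)^{2}\rangle},\qquad L(t):=\left(\int_{\R^{d}}\cC(r,t)\,dr\right)^{\frac{1}{d}}.
\end{equation*}
Thus $\cC$ is the correlation function of \cite{KWZ} for $Q-\E Q$, taken per unit volume. It satisfies $0\leq\cC\leq 1$ (see section \ref{sec:scaling}), and $L^{d}$ is the structure factor at zero wave number.

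\subsection{The Main Results}
Our principal result is the following.

\begin{thm}\label{thm:growth}
Let $d\geq 2$ and $h=0$. There exist $\gamma>0$, depending only on $d$, and a deterministic set of times $\cE$ with $|\cE\cap[T,2T]|=\mathcal{O}(T(\log T)^{-4})$, such that for all sufficiently large $t\notin\cE$,
\begin{equation}\label{balls}
\Prob\left(u(x,t)\geq 1-t^{-1}\ \text{ for all }\ |x|\leq t^{\frac{1}{2}}(\log t)^{-\gamma}\right)\geq(\log t)^{-\gamma}.
\end{equation}
The same bound holds for $-u$, and
\begin{equation}\label{length}
L(t)\geq t^{\frac{1}{2}}(\log t)^{-\gamma}.
\end{equation}
\end{thm}

The unbiased system also orders locally, although neither phase prevails.

\begin{thm}\label{thm:order}
Let $d\geq 2$ and $h=0$. For all large $t$ and all $r\in\R^{d}$,
\begin{equation*}
\langle e(\cdot,t)\rangle\leq\frac{C}{\log t}\qquad\text{and}\qquad 1-\cC(r,t)\leq\frac{C|r|}{\log t}.
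\end{equation*}
Almost surely, $\limsup_{t\rightarrow\infty}u(x,t)=1$ and $\liminf_{t\rightarrow\infty}u(x,t)=-1$ for every $x\in\R^{d}$.
\end{thm}

Any bias changes this picture completely, even one much smaller than the noise.

\begin{thm}\label{thm:bias}
Let $d\geq 2$, and suppose also that the density of $\xi_{0}$ is bounded away from zero on $[-\bar{\xi},\bar{\xi}]$. For every $h>0$ there exist $C,\alpha>0$ such that, for all $T\geq 1$,
\begin{equation*}
\Prob\left(u(x,t)\geq 1-t^{-1}\ \text{ for all }\ t\geq T\ \text{ and }\ |x|\leq t^{\frac{1}{2}}\right)\geq 1-CT^{-\alpha}.
\end{equation*}
In particular, for every $h\neq 0$, almost surely $u(\cdot,t)\rightarrow\operatorname{sign}h$ locally uniformly.
\end{thm}

\begin{rem}
Theorems \ref{thm:order} and \ref{thm:bias} show that the threshold for the selection of a phase is exactly $h=0$. The analogous statement for the zero-temperature Ising model on $\Z^{d}$ is the folklore conjecture $p_{c}=1/2$ recorded by \textsc{Morris} \cite{Mor}. For that model, \textsc{Fontes, Schonmann and Sidoravicius} \cite{FSS} proved $p_{c}<1$, \textsc{Morris} proved $p_{c}\rightarrow 1/2$ as $d\rightarrow\infty$, and \textsc{Nanda, Newman and Stein} \cite{NNS} proved that every spin flips infinitely often in the unbiased planar case. We make no claim about the lattice model.
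\end{rem}

\subsection{Structure of the Paper}
Section \ref{sec:prelim} contains deterministic preliminaries. The randomness is then used twice, once against each of the obstacles mentioned above.

In section \ref{sec:curv} we exclude unstable equilibria. With high probability the derivative of $u$ with respect to the bias grows only polynomially in time, and this forces most interfaces to be flat on scales just below $t^{1/2}$. The estimate is a dynamic counterpart of the curvature inequality for stable equilibria of \textsc{Sternberg and Zumbrun} \cite{SZ} and \textsc{Tonegawa} \cite{Ton}. One-sided perturbations also underlie the generic regularity theory for mean curvature flow of \textsc{Chodosh, Choi, Mantoulidis and Schulze} \cite{CCMS}.

In sections \ref{sec:walls} and \ref{sec:scaling} we exclude stripes. A flat interface carries a possibly very thin \emph{wall} of the positive phase. The presence of a wall is an increasing event. As with crossings in percolation theory, the inequality of \textsc{Harris} \cite{Har} then shows that walls in several directions pass through one point with appreciable probability. We prove that such a corner expels all interfaces from a large ball, which gives theorem \ref{thm:growth}.

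In section \ref{sec:bias} we combine this with a sharp threshold argument to prove theorem \ref{thm:bias}.

\subsection{Notation}
From now on $c$ and $C$ denote positive constants depending only on $d$ and the law of $\xi_{0}$ (and on $h$ in section \ref{sec:bias}). We write $f\lesssim g$ for $f\leq Cg$, and $f\asymp g$ when also $g\lesssim f$. Integrals with no domain are over $\R^{d}$, and $B_{r}:=B(0,r)$. We fix a smooth even function $\chi:\R\rightarrow[0,1]$ which equals $1$ on $[-\frac{1}{2},\frac{1}{2}]$ and is supported in $(-1,1)$. The time scale $T$ is always taken sufficiently large, and
\begin{equation*}
\Lambda:=\log T,\qquad N:=2d+4.
\end{equation*}
Until section \ref{sec:bias} we take $h=0$.

\section{Some Preliminary Results}\label{sec:prelim}

In this section $u$ is any solution of \eqref{AC} with $|u(\cdot,0)|\leq\bar{\xi}$.

\subsection{A Change of Unknown}
By comparison with spatially constant solutions, $u$ stays away from $\pm 1$ on bounded time intervals. We define $s$, $p$ and $q$ by
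\begin{equation*}
u=\tanh s,\qquad p:=1-u^{2}=\cosh^{-2}s,\qquad q:=1-|\nabla s|^{2},
\end{equation*}
and write $s_{i}$ for the spatial derivatives of $s$ in any orthonormal coordinates. For a single flat interface, $s$ is the signed distance and $q=0$. Equation \eqref{AC} becomes
\begin{equation}\label{seq}
\partial_{t}s=\Delta s+2uq.
\end{equation}
Let $w>0$ solve the linearised equation
\begin{equation}\label{weq}
\partial_{t}w=\Delta w+(2-6u^{2})w,\qquad w(\cdot,0)=1,
\end{equation}
and put $\omega:=w/p$. Both $s_{i}$ and $\omega$ solve the linearisation of \eqref{seq}. In terms of the operator
\begin{equation*}
\cL f:=\partial_{t}f-p^{-2}\dv(p^{2}\nabla f)=\partial_{t}f-\Delta f+4u\nabla s\cdot\nabla f,
\end{equation*}
this gives
\begin{equation}\label{lin}
\cL s_{i}=2pq\,s_{i},\qquad \cL\omega=2pq\,\omega,\qquad \cL q=2|\nabla^{2}s|^{2}-4pq(1-q).
\end{equation}
The next lemma is a form of the gradient bound of \textsc{Modica} \cite{Mod}; compare \textsc{Ilmanen} \cite{Ilm}.

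\begin{lem}\label{lem:bounds}
For $t\geq 2$ we have $|\nabla s|+|\nabla^{2}s|\leq C$, $\ pq\geq-C\exp(-2t)$ and $\omega\geq c$.
\end{lem}
\begin{proof}
On bounded subintervals of $[1,\infty)$ all the functions involved have bounded derivatives, so the maximum principle applies. At $t=1$ we have $|\nabla s|\leq C$ and $\omega\geq w\geq\exp(-4)$.

Since $\cL q\geq 0$ where $q<0$, the bound on $\nabla s$ persists. The equation for $s_{i}$ then has bounded coefficients, and interior estimates bound $\nabla^{2}s$. Next, using $\nabla p=-2up\nabla s$ and $(\partial_{t}-\Delta)p=-4u^{2}p+2p^{2}|\nabla s|^{2}$, we find
\begin{equation*}
(\partial_{t}-\Delta)(pq)=2p|\nabla^{2}s|^{2}-\left(4u^{2}+2p|\nabla s|^{2}\right)pq.
\end{equation*}
The bracket is at least $2$ where $q<0$, which gives the bound on $pq$. Finally, $\cL\omega\geq-C\exp(-2t)\omega$, and so $\omega\geq c$.
\end{proof}

We assume $t\geq 2$ from now on. We measure the failure of the interfaces to be flat and well separated by the density
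\begin{equation*}
\kappa:=p^{2}\left(|\nabla^{2}s|^{2}+q^{2}+p|q|\right).
\end{equation*}
Since $e=p^{2}(1-q/2)$ and $|\nabla\log p|\leq C$, we have
\begin{equation}\label{basic}
e\asymp p^{2},\qquad(\partial_{t}u)^{2}\lesssim\kappa\lesssim e\lesssim 1,\qquad p(x,t)^{2}\lesssim\int_{B(x,1)}e(\cdot,t).
\end{equation}
The energy density and the stress tensor $\Sigma:=eI-\nabla u\otimes\nabla u$ satisfy
\begin{equation}\label{energy}
\partial_{t}e=-(\partial_{t}u)^{2}+\dv(\partial_{t}u\,\nabla u),\qquad\dv\Sigma=-\partial_{t}u\,\nabla u.
\end{equation}

We call a positive Lipschitz function $\phi$ on $\R^{d}$ a \emph{weight of scale} $r\in[1,\sqrt{T}]$ if $|\nabla\phi|\leq\phi/r$ and $\phi\leq 3\phi_{0}$, where
\begin{equation*}
\phi_{0}(x):=\exp(-|x|/\sqrt{T}).
\end{equation*}
For a given weight we write
\begin{equation*}
m(t):=\int\phi\,e(\cdot,t),\qquad K(t):=\int\phi\,\kappa(\cdot,t).
\end{equation*}
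By \eqref{energy} and Young's inequality,
\begin{equation}\label{gronwall}
m'\leq r^{-2}m.
\end{equation}

\subsection{Two Integral Estimates}
The first estimate shows that the distribution of the energy over positions and normal directions changes slowly when $\kappa$ is small.

\begin{lem}\label{lem:evol}
Let $\psi\in W^{1,1}(\R^{d})$ be Lipschitz and let $f:\R^{d}\rightarrow\R$ be smooth. Let $\|f\|$ be the supremum of $|f|+|\nabla f|$ over the range of $\nabla s$. Then
\begin{equation*}
\left|\frac{d}{dt}\int\psi f(\nabla s)\,e+\sum_{i,j}\int\psi\,e\,\partial_{ij}f(\nabla s)\,\nabla s_{i}\cdot\nabla s_{j}\right|\lesssim\|f\|\int\left(|\psi|\kappa+|\nabla\psi|\sqrt{e\kappa}\right).
\end{equation*}
\end{lem}
\begin{proof}
By \eqref{lin}, $e\,\partial_{t}s_{i}=(1-q/2)\big(\dv(p^{2}\nabla s_{i})+2p^{3}qs_{i}\big)$. Using this and \eqref{energy}, and integrating by parts, we see that the expression inside the modulus equals
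\begin{equation*}
\sum_{i}\int\partial_{i}f\left(\tfrac{1}{2}\psi p^{2}\nabla q\cdot\nabla s_{i}-e\nabla\psi\cdot\nabla s_{i}+2\psi e\,pq\,s_{i}-\psi\,\partial_{t}u\,\nabla u\cdot\nabla s_{i}\right)-\int f\left(\psi(\partial_{t}u)^{2}+\partial_{t}u\,\nabla u\cdot\nabla\psi\right).
\end{equation*}
Each term has the stated bound, because $|\nabla q|\lesssim|\nabla^{2}s|$ and $|\nabla u|\lesssim p$.
\end{proof}

The second estimate shows that the energy is shared equally between the two sides of an interface. We put
\begin{equation*}
k_{\pm}:=2p^{2}\mathbf{1}_{\{\pm s>0\}},
\end{equation*}
and regard $k_{\pm}$ as functions of $s$ when convenient.

\begin{lem}\label{lem:sides}
For every compactly supported Lipschitz function $H$,
\begin{equation*}
\left|\int H(p^{2}-k_{\pm})\right|\lesssim\int\left(e|\nabla H|+|H|\sqrt{e\kappa}\right).
\end{equation*}
\end{lem}
\begin{proof}
As a function of $s$, the difference $p^{2}-k_{\pm}$ has the primitive $P(s)=\pm\int_{|s|}^{\infty}\cosh^{-4}$, and $|P(s)|\lesssim p^{2}$. Since $1=|\nabla s|^{2}+q$, the integral equals $-\int P(s)\dv(H\nabla s)+\int H(p^{2}-k_{\pm})q$.
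\end{proof}

\subsection{A Remark on Level Curves}
The following lemma lets us extract topological information from planar slices, with no regularity theory for the interfaces.

\begin{lem}\label{lem:slice}
Fix a time, a sign $\pm$, orthonormal coordinates $y_{1},\dots,y_{d}$, indices $i\neq j$, and compact intervals $I_{i}$ and $I_{j}$. Let $F$ be a Lipschitz function which vanishes unless $y_{i}$ is in the interior of $I_{i}$, and suppose that $Fs_{i}>0$ wherever $F\neq 0$. Set
\begin{equation*}
\nu:=\int_{I_{i}}k_{\pm}Fs_{i}\,dy_{i},\qquad J:=k_{\pm}\left|s_{j}\,\partial_{i}F-s_{i}\,\partial_{j}F\right|.
\end{equation*}
\begin{enumerate}
\item[(a)] We have $|\partial_{j}\nu|\leq\int_{I_{i}}J\,dy_{i}$ in the sense of distributions.
\item[(b)] Fix the coordinates other than $y_{i}$ and $y_{j}$. Suppose that the rectangle $I_{i}\times I_{j}$ contains no path in $\{\pm u>0\}$ joining the two sides on which $y_{j}$ is constant. Then $\nu\leq\iint_{I_{i}\times I_{j}}J$ for every $y_{j}$ in the interior of $I_{j}$.
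\end{enumerate}
\end{lem}
\begin{proof}
Let $\Psi$ be a primitive of $k_{\pm}$, evaluated at $s$, so that $\nu=\int F\partial_{i}\Psi\,dy_{i}$. The identity $\partial_{j}\nu=\int(\partial_{j}F\partial_{i}\Psi-\partial_{i}F\partial_{j}\Psi)\,dy_{i}$ holds for smooth functions, and by mollification for Lipschitz ones. This proves (a).

For (b), fix a level $\lambda$ with $\pm\lambda>0$. In the open rectangle, each component of $\{s=\lambda,\ F\neq 0\}$ is a smooth graph over an open interval of values of $y_{j}$. Suppose that $|F|$ were bounded away from zero on some component. By compactness, so would be $|s_{i}|$. The graph would then be Lipschitz, with $F\neq 0$ at both of its endpoints. By the implicit function theorem these endpoints would lie on the two sides where $y_{j}$ is constant, contrary to the hypothesis.

Hence $\inf|F|=0$ on every component, and $\sup|F|$ is at most the variation of $F$ along it. Each component meets a line $\{y_{j}=z\}$ at most once, so
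\begin{equation*}
\sum_{\{s=\lambda,\ y_{j}=z\}}|F|\leq\int_{\{s=\lambda,\ F\neq 0\}}\frac{|s_{j}\partial_{i}F-s_{i}\partial_{j}F|}{(s_{i}^{2}+s_{j}^{2})^{1/2}}\,d\mathcal{H}^{1}
\end{equation*}
for almost every such $\lambda$. We integrate against $k_{\pm}(\lambda)\,d\lambda$, using the area formula on the left and the coarea formula on the right.
\end{proof}

\section{A Curvature Estimate}\label{sec:curv}

\subsection{Sensitivity to the Initial Data}
We return to the random data \eqref{data}. Near an unstable equilibrium the solution $w$ of \eqref{weq} grows exponentially. On average it cannot do so.

\begin{lem}\label{lem:sens}
We have $\E w(x,t)\lesssim(1+t)^{d}$. Consequently the event
\begin{equation*}
\cS_{T}:=\left\{\int_{T/2}^{3T}\int_{B_{T}}w\leq T^{2d+3}\right\}
\end{equation*}
has probability at least $1-T^{-1}$.
\end{lem}
\begin{proof}
We have $w=\sum_{k}w_{k}$, where $w_{k}:=\partial u/\partial\xi_{k}$. The maximum principle gives
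\begin{equation}\label{gauss}
0\leq w_{k}(x,t)\leq\exp(2t)\int_{k+[-\frac{1}{2},\frac{1}{2}]^{d}}\frac{\exp(-|x-y|^{2}/4t)}{(4\pi t)^{d/2}}\,dy.
\end{equation}
Thus the sites with $|k-x|\geq C(1+t)$ contribute at most $1$ to $w$. For each of the other sites we integrate first in $\xi_{k}$. As $u$ is increasing in $\xi_{k}$ and $|u|\leq 1$, we find that $\E w_{k}$ is at most twice the supremum of the density. This proves the first assertion, and Markov's inequality gives the second.
\end{proof}

\subsection{A Weighted Energy Inequality}
The main result of this section is the following.

\begin{prop}\label{prop:curv}
On the event $\cS_{T}$, for every weight $\phi$ of scale $r$ and every interval $[t_{1},t_{2}]\subset[T/2,3T]$ of length at most $r^{2}$,
\begin{equation*}
\int_{t_{1}}^{t_{2}}K(t)\,dt\lesssim\Lambda\left(m(t_{1})+T^{-N}\right).
\end{equation*}
\end{prop}
\begin{proof}
Set $\beta:=1/\Lambda$, $Z:=\log\omega$, $X:=\nabla\log\phi$ and $g:=\phi\,\omega^{-\beta}$. Consider
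\begin{equation*}
\widetilde{m}(t):=\int g\,\widetilde{e},\qquad\text{where}\quad\widetilde{e}:=e-\tfrac{3}{8}\beta p^{2}q=p^{2}\left(1-\left(\tfrac{1}{2}+\tfrac{3}{8}\beta\right)q\right)\asymp p^{2}.
\end{equation*}
We have $\nabla g=g(X-\beta\nabla Z)$ and $\partial_{t}g=-\beta g\,\partial_{t}Z$. From \eqref{lin} and \eqref{energy},
\begin{align*}
p^{2}\partial_{t}Z&=\dv(p^{2}\nabla Z)+p^{2}\left(2pq+|\nabla Z|^{2}\right),\\
\partial_{t}e&=\dv(p^{2}\partial_{t}s\,\nabla s)-p^{2}(\partial_{t}s)^{2},\\
\partial_{t}(p^{2}q)&=\dv(p^{2}\nabla q)+p^{2}\left(2|\nabla^{2}s|^{2}-4pq(1-q)-4uq\,\partial_{t}s\right).
\end{align*}
We differentiate $\widetilde{m}$ and integrate the three divergences by parts. The result is
\begin{equation}\label{mtilde}
\widetilde{m}'=\int gp^{2}\left(-(\partial_{t}s)^{2}-\beta\mathsf{M}+\mathsf{R}\right),
\end{equation}
where
\begin{align*}
\mathsf{M}&=\tfrac{3}{4}|\nabla^{2}s|^{2}+\tfrac{1}{2}\nabla q\cdot\nabla Z+\left(1-\tfrac{q}{2}\right)|\nabla Z|^{2}+\tfrac{1}{2}pq(1+q),\\
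|\mathsf{R}|&\lesssim|\partial_{t}s|\big(|X|+\beta|\nabla Z|+\beta|q|\big)+\beta|X|\big(|\nabla^{2}s|+|\nabla Z|\big)+\beta^{2}\big(|\nabla^{2}s|^{2}+|\nabla Z|^{2}+q^{2}\big).
\end{align*}
Now $1-q/2=(1+|\nabla s|^{2})/2$ and
\begin{equation*}
\tfrac{1}{2}|\nabla q||\nabla Z|\leq|\nabla^{2}s||\nabla s||\nabla Z|\leq\tfrac{1}{2}|\nabla^{2}s|^{2}+\tfrac{1}{2}|\nabla s|^{2}|\nabla Z|^{2}.
\end{equation*}
Together with lemma \ref{lem:bounds}, this yields
\begin{equation*}
\mathsf{M}\geq\tfrac{1}{4}|\nabla^{2}s|^{2}+\tfrac{1}{2}|\nabla Z|^{2}+\tfrac{1}{2}p|q|+\tfrac{1}{2}pq^{2}-C\exp(-2t).
\end{equation*}
Moreover, \eqref{seq} gives $q^{2}=pq^{2}+\frac{1}{4}(\partial_{t}s-\Delta s)^{2}$. As $\beta$ is small, Young's inequality absorbs $\mathsf{R}$ in \eqref{mtilde} at the cost of a term $C|X|^{2}$. For $t\geq T/2$ we obtain
\begin{equation*}
\widetilde{m}'\leq-c\beta\int g\kappa+Cr^{-2}\widetilde{m}.
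\end{equation*}
Since $\omega\geq c$, we have $g\lesssim\phi$, and hence $\int_{t_{1}}^{t_{2}}\int g\kappa\lesssim\Lambda\,m(t_{1})$.

It remains to replace $g$ by $\phi$. Let $n:=2d+3+N$. Where $w\leq T^{n}$ and $p\geq T^{-n}$, we have $\omega^{-\beta}\geq\exp(-2n)$, and so $\phi\lesssim g$. The rest of space-time contributes $\mathcal{O}(T^{-N})$ to $\iint\phi\kappa$. Indeed, $\kappa\lesssim T^{-2n}$ where $p<T^{-n}$; on $\cS_{T}$ the set $\{w>T^{n},\ |x|\leq T\}$ has space-time measure at most $T^{-N}$; and the integral of $\phi$ outside $B_{T}$ is smaller than any power of $T$.
\end{proof}

\section{Walls and Corners}\label{sec:walls}

We fix three small parameters and three lengths:
\begin{equation}\label{params}
\begin{gathered}
\eps:=\Lambda^{-30d},\qquad\vartheta:=\eps^{3d+2},\qquad\eta:=\vartheta^{d+2},\\
\ell:=\eta\Lambda^{-5}\sqrt{T},\qquad\rho:=\Lambda^{-2}\ell,\qquad D:=\eps\ell.
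\end{gathered}
\end{equation}
Thus $D\ll\rho\ll\ell$, and each of these lengths is $\sqrt{T}$ divided by a power of $\log T$. Throughout this section, $t_{0}\in[T,2T]$ and $I:=[t_{0}-\ell^{2},t_{0}]$.

\begin{defn}
Given $x_{0}\in\R^{d}$ and an orthonormal frame $\bn=(n_{1},\dots,n_{d})$, we use the coordinates $y_{j}:=(x-x_{0})\cdot n_{j}$. For $i<d$, an \emph{$i$-slice} is a rectangle $\{|y_{i}|\leq\ell,\ |y_{d}|\leq D\}$ on which the other $d-2$ coordinates take a fixed value in $[-\ell,\ell]^{d-2}$. It is \emph{blocked} at time $t$ if it contains a path in $\{u(\cdot,t)>0\}$ from the side $y_{i}=-\ell$ to the side $y_{i}=\ell$.

A time is \emph{regular} if, for each $i<d$, the proportion of $i$-slices which are not blocked is at most $\eps^{d-1}$. We say there is a \emph{wall} at $(x_{0},\bn)$ if the proportion of times in $I$ which are not regular is at most $\eps$.
\end{defn}

Proportions refer to Lebesgue measure. When $d=2$ there is a single slice, and a time is regular if that slice is blocked. The essential feature of the definition is that increasing $u$ cannot destroy a wall.

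\subsection{Flat Interfaces Carry Walls}

\begin{prop}\label{prop:wall}
There is a deterministic family $\mathcal{F}$ of at most $\Lambda^{\gamma_{0}}$ pairs $(x_{0},\bn)$, with $x_{0}\in\Z^{d}$ and $\gamma_{0}=\gamma_{0}(d)$, which has the following property. If
\begin{equation}\label{flat}
\overline{m}:=\ell^{-2}\int_{I}\int\phi_{0}\,e\geq T^{-N}\qquad\text{and}\qquad\int_{I}\int\phi_{0}\,\kappa\leq\eta^{2}\,\overline{m},
\end{equation}
then there is a wall at some member of $\mathcal{F}$.
\end{prop}
\begin{proof}
Let $x_{0}$ range over the points of the lattice $\lfloor D/(4d)\rfloor\Z^{d}$ in $B_{\Lambda^{2}\sqrt{T}}$. Let $n_{d}$ range over a maximal $\vartheta$-separated subset of the unit sphere, and complete each $n_{d}$ to one frame. This defines $\mathcal{F}$.

\subsubsection*{Choice of a member}
For a member of $\mathcal{F}$, let $\cQ$ be the cube $\{\max_{j}|y_{j}|\leq\ell\}$, and put
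\begin{equation*}
\zeta:=\prod_{j<d}\chi\left(\frac{y_{j}}{\ell}\right),\qquad F:=\chi\left(\frac{y_{d}}{D}\right)\chi\left(\frac{|\nabla s-n_{d}|}{4\vartheta}\right),
\end{equation*}
\begin{equation*}
A:=\ell^{-2}\int_{I}\int\zeta Fe,\qquad A_{1}:=\ell^{-2}\int_{I}\int_{\cQ\cap\{|\nabla s-n_{d}|\leq 4\vartheta\}}e,\qquad A_{2}:=\int_{I}\int_{\cQ}\left(\ell^{-2}e+\eta^{-2}\kappa\right).
\end{equation*}
If $|x|\leq\frac{1}{2}\Lambda^{2}\sqrt{T}$ and $|q(x,t)|\leq\vartheta$, then $\zeta F=1$ at $(x,t)$ for some member. By \eqref{flat}, all other points contribute $o(\overline{m})$ to $\overline{m}$: we have $e\lesssim\vartheta^{-2}\kappa$ where $|q|>\vartheta$, and the tail of $\phi_{0}$ is smaller than any power of $T$.

On the other hand, a point $x$ can lie in $\cQ$ for only $\mathcal{O}(\eps^{-d})$ centres $x_{0}$. There are $\mathcal{O}(\vartheta^{1-d})$ directions $n_{d}$, of which $\mathcal{O}(1)$ lie within $4\vartheta$ of a given vector. Since $\phi_{0}\asymp\phi_{0}(x_{0})$ on $\cQ$, we deduce
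\begin{equation*}
\sum_{\mathcal{F}}\phi_{0}(x_{0})A\gtrsim\overline{m},\qquad\sum_{\mathcal{F}}\phi_{0}(x_{0})\left(A_{1}+\vartheta^{d-1}A_{2}\right)\lesssim\eps^{-d}\,\overline{m}.
\end{equation*}
We fix a member for which $A>0$ and $A_{1}+\vartheta^{d-1}A_{2}\lesssim\eps^{-d}A$. With $\sigma:=\eps^{2d+1}$, the choices \eqref{params} and the Cauchy--Schwarz inequality give
\begin{equation}\label{small}
\frac{\vartheta}{\eps}A_{1}+\frac{\eta}{\vartheta\eps}A_{2}+\frac{A_{2}}{D}\lesssim\sigma A,\qquad\int_{I}\int_{\cQ}\sqrt{e\kappa}\leq\eta\ell A_{2}.
\end{equation}

\subsubsection*{The selected interfaces persist in time}
The function $t\mapsto\int\zeta Fe$ has mean $A$ over $I$. By lemma \ref{lem:evol} and \eqref{small}, its total variation on $I$ is at most a constant times
\begin{equation*}
\vartheta^{-2}\eta^{2}A_{2}+(\vartheta D)^{-1}\eta\ell A_{2}\lesssim\sigma A.
\end{equation*}
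Hence $\int\zeta Fe\geq A/2$ throughout $I$. Since $|\nabla(\zeta F)|\lesssim D^{-1}+\vartheta^{-1}|\nabla^{2}s|$, lemma \ref{lem:sides} gives
\begin{equation}\label{plus}
\ell^{-2}\int_{I}\left|\int\zeta F(p^{2}-k_{+})\right|dt\lesssim\frac{A_{2}}{D}+\frac{\eta A_{2}}{\vartheta\ell}\lesssim\sigma A.
\end{equation}

\subsubsection*{They cross most slices}
Where $|\nabla s-n_{d}|\leq 4\vartheta$ we have $s_{d}\geq\frac{1}{2}$, and $|s_{j}|\leq 4\vartheta$ for $j<d$. We may therefore use lemma \ref{lem:slice} with integration variable $y_{d}$. Put
\begin{equation*}
\nu:=\int_{-D}^{D}k_{+}Fs_{d}\,dy_{d},\qquad J:=\sum_{j<d}k_{+}|s_{j}\partial_{d}F-s_{d}\partial_{j}F|\lesssim\frac{\vartheta}{D}\,e\,\mathbf{1}_{\{|\nabla s-n_{d}|\leq 4\vartheta\}}+\frac{\sqrt{e\kappa}}{\vartheta}.
\end{equation*}
By \eqref{small}, the mean of $\ell\int_{\cQ}J$ over $I$ is $\mathcal{O}(\sigma A)$. With \eqref{plus} and Markov's inequality, this shows that
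\begin{equation*}
\left|\int\zeta F(p^{2}-k_{+})\right|+\ell\int_{\cQ}J\leq\sqrt{\sigma}A
\end{equation*}
outside a proportion $\mathcal{O}(\sqrt{\sigma})$ of times in $I$.

Fix a time at which this holds. The mean $\overline{\nu}$ of $\nu$ over $[-\ell,\ell]^{d-1}$ then satisfies $\overline{\nu}\gtrsim\ell^{1-d}A$. By lemma \ref{lem:slice}(a) and the Poincar\'{e} inequality, the mean of $|\nu-\overline{\nu}|$ is $\mathcal{O}(\sqrt{\sigma}\,\overline{\nu})$. For each $j<d$, the mean over all $j$-slices of the integral of $J$ on the slice is also $\mathcal{O}(\sqrt{\sigma}\,\overline{\nu})$. Thus, outside a proportion $\mathcal{O}(\sqrt{\sigma})$ of the $j$-slices,
\begin{equation*}
\sup_{|y_{j}|<\ell}\nu>\frac{\overline{\nu}}{2}>\iint_{\text{slice}}J.
\end{equation*}
Such a slice is blocked, by lemma \ref{lem:slice}(b). Since $\sqrt{\sigma}=o(\eps^{d})$, there is a wall at $(x_{0},\bn)$.
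\end{proof}

\subsection{Corners Expel Interfaces}
Let $G$ be the group of signed permutations of the standard coordinates of $\R^{d}$.

\begin{prop}\label{prop:corner}
Suppose that $\cS_{T}$ occurs, and that for some frame $\bn$ there is a wall at $(0,g\bn)$ for every $g\in G$. Then
\begin{equation*}
\int_{B_{\rho}}e(\cdot,t_{0})\lesssim T^{-N}.
\end{equation*}
\end{prop}

We use the weighted energy identity familiar from \textsc{Brakke} \cite{Bra} and \textsc{Ilmanen} \cite{Ilm}. A strictly convex weight makes the energy decay, but no such weight is integrable. We choose one whose failure of convexity is confined to the walls and is normal to them. It is then felt only by interfaces which cross a wall.

\begin{proof}
Let $\Theta$ be the even $C^{1}$ function on $\R$ with $\Theta(0)=0$ and $\Theta''=(2/D)\mathbf{1}_{[-D/2,D/2]}$. Then $|\Theta'|\leq 1$ and $\Theta(z)\geq|z|-D/4$. Define
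\begin{equation*}
\Phi(x):=\sqrt{\ell^{2}+|x|^{2}}-\ell-\frac{2d}{|G|}\sum_{g\in G}\Theta(x\cdot gn_{d}),\qquad\phi:=\exp\left(\frac{\Phi}{(2d+1)\rho}\right).
\end{equation*}
The mean of $(x\cdot gn_{d})^{2}$ over $G$ is $|x|^{2}/d$, so the mean of $|x\cdot gn_{d}|$ is at least $|x|/d$. Hence $\Phi\leq dD-|x|$. Also $|\nabla\Phi|\leq 2d+1$. Therefore $\phi$ is a weight of scale $\rho$, and $\phi\geq\exp(-1)$ on $B_{\rho}$.

Since $\ell/\rho=\Lambda^{2}$, both $\phi$ and its integral are smaller than any power of $T$ outside $B_{\ell/2}$. Thus $\overline{\phi}:=(\phi-T^{-2N})_{+}$ is supported in $B_{\ell/2}$, and
\begin{equation}\label{trunc}
|\nabla\overline{\phi}|\leq\phi/\rho,\qquad\int(\phi-\overline{\phi})\lesssim T^{-N-2}.
\end{equation}

\subsubsection*{The energy inequality}
By \eqref{energy}, $m'\leq-\int\Sigma:\nabla^{2}\phi$. We have
\begin{equation*}
\Sigma=\left(|\nabla u|^{2}I-\nabla u\otimes\nabla u\right)+\tfrac{1}{2}p^{2}q\,I,\qquad\tr\Sigma=(d-1)e+\tfrac{1}{2}p^{2}q.
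\end{equation*}
By lemma \ref{lem:bounds}, up to errors $\mathcal{O}(\exp(-T))$ the matrix $\Sigma$ is nonnegative and $\tr\Sigma\geq e$. It is here that we need $d\geq 2$. The Hessian of $\sqrt{\ell^{2}+|x|^{2}}$ is nonnegative, and its eigenvalues are at least $c/\ell$ on $B_{\ell}$. The term of $\nabla^{2}\phi$ containing $\nabla\Phi\otimes\nabla\Phi$ is nonnegative. Therefore
\begin{equation}\label{decay}
m'\leq-\frac{c}{\ell\rho}\,m+\frac{C}{\rho D}\sum_{g\in G}\int_{\{|x\cdot gn_{d}|\leq D/2\}}\overline{\phi}\,\big|gn_{d}\cdot\Sigma\,gn_{d}\big|+CT^{-N-2}.
\end{equation}
In the coordinates of the wall at $(0,g\bn)$, we have $gn_{d}\cdot\Sigma\,gn_{d}=\sum_{i<d}p^{2}s_{i}^{2}+\frac{1}{2}p^{2}q$.

Let $I_{1}=[t_{1},t_{1}+\rho^{2}]\subset I$ and $\mu:=m(t_{1})+T^{-N}$. We claim that for each wall and each $i<d$,
\begin{equation}\label{flux}
\frac{1}{D}\int_{I_{1}}\int_{\{|y_{d}|\leq D/2\}}\overline{\phi}\,p^{2}\left(s_{i}^{2}+|q|\right)\lesssim\Lambda^{-4}\rho\mu.
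\end{equation}
Assume this for the moment. By \eqref{gronwall}, $m\gtrsim m(t_{1}+\rho^{2})$ on $I_{1}$, so integrating \eqref{decay} gives
\begin{equation*}
(1+c\Lambda^{-2})\,m(t_{1}+\rho^{2})\leq(1+C\Lambda^{-4})\,m(t_{1})+C\Lambda^{-4}T^{-N}.
\end{equation*}
We iterate over $\lfloor\Lambda^{4}\rfloor$ consecutive intervals ending at $t_{0}$, starting from the trivial bound $m\lesssim T^{d/2}$. This yields $m(t_{0})\lesssim T^{d/2}\exp(-c\Lambda^{2})+T^{-N}$, which proves the proposition.

\subsubsection*{Reduction of \eqref{flux} to the negative phase}
By \eqref{gronwall} and proposition \ref{prop:curv}, we have $m\lesssim\mu$ on $I_{1}$ and $\int_{I_{1}}K\lesssim\Lambda\mu$. The function $B(t):=\mu/\rho+\sqrt{\mu K(t)}$ therefore satisfies
\begin{equation}\label{B}
\int_{I_{1}}B^{2}\lesssim\Lambda\mu^{2},\qquad\int_{I_{1}}B\lesssim\Lambda\rho\mu.
\end{equation}
Lemma \ref{lem:sides} with $H=\overline{\phi}\,\chi(y_{d}/D)s_{i}^{2}$, and the bound $p^{2}|q|\lesssim\sqrt{e\kappa}$, give
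\begin{equation*}
\frac{1}{D}\int_{\{|y_{d}|\leq D/2\}}\overline{\phi}\,p^{2}\left(s_{i}^{2}+|q|\right)\lesssim\frac{1}{D}\int_{\{|y_{d}|\leq D\}}\overline{\phi}\,k_{-}s_{i}^{2}+\frac{\rho}{D^{2}}B.
\end{equation*}
The last term is harmless, because $\rho/D^{2}\leq T^{-1/3}$.

We split the other term according to the tilt of the interface. Let $\theta:=\eps^{1/4}$, $f_{1}(z):=z\,\chi(z/(2\theta))$ and $f_{2}(z):=z-f_{1}(z)$. For $l=1,2$ define
\begin{equation*}
F_{l}:=\overline{\phi}\,f_{l}(s_{i}),\qquad\nu_{l}:=\int_{-\ell}^{\ell}k_{-}F_{l}\,s_{i}\,dy_{i},\qquad V_{l}:=\frac{1}{D}\int_{\{|y_{d}|\leq D\}}\nu_{l}.
\end{equation*}
Here $\nu_{l}$ is a compactly supported function on $\R^{d-1}$, and the term to be estimated is $V_{1}+V_{2}$. The integral of $\nu_{l}$ over any hyperplane on which $y_{d}$ is constant is at most $\|\partial_{d}\nu_{l}\|_{1}$. Hence lemma \ref{lem:slice}(a) gives
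\begin{equation}\label{V}
V_{l}\lesssim\|\nabla\nu_{l}\|_{L^{1}(\R^{d-1})}\lesssim\int e|\nabla F_{l}|\lesssim B.
\end{equation}

\subsubsection*{Interfaces of small tilt}
Put $K_{\theta}:=\int_{\{|s_{i}|\leq 2\theta\}}\phi\,e|\nabla s_{i}|^{2}$. We apply lemma \ref{lem:evol} with $\psi=\phi$ and $f(v)=(\theta^{2}+v_{i}^{2})^{1/2}$. This function is convex, has $\|f\|\lesssim 1$, and satisfies $\partial_{ii}f\gtrsim 1/\theta$ for $|v_{i}|\leq 2\theta$. Integrating over $I_{1}$, we obtain
\begin{equation*}
\frac{1}{\theta}\int_{I_{1}}K_{\theta}\lesssim\mu+\int_{I_{1}}\left(K+\frac{B}{\rho}\right)\lesssim\Lambda\mu.
\end{equation*}
By \eqref{V}, $V_{1}\lesssim\int e|\nabla F_{1}|\lesssim\theta\mu/\rho+\sqrt{\mu K_{\theta}}$. Consequently
\begin{equation}\label{e1}
\int_{I_{1}}V_{1}\lesssim(\theta\Lambda)^{1/2}\rho\mu=\eps^{1/8}\Lambda^{1/2}\rho\mu.
\end{equation}

\subsubsection*{Interfaces of large tilt}
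A blocked $i$-slice contains no path in $\{u<0\}$ from $y_{d}=-D$ to $y_{d}=D$, since such a path would meet the blocking one. By lemma \ref{lem:slice}(b), the blocked slices contribute at most $C\int_{\{|y_{d}|\leq D\}}k_{-}|\nabla F_{2}|$ to $V_{2}$. Now $\nabla F_{2}$ vanishes where $|s_{i}|<\theta$, while \eqref{trunc} and \eqref{V} give
\begin{equation*}
\int_{\{|y_{d}|\leq D,\ |s_{i}|\geq\theta\}}\phi\,k_{-}\lesssim\theta^{-2}\left(D(V_{1}+V_{2})+T^{-N-2}\right)\lesssim\theta^{-2}DB.
\end{equation*}
By the Cauchy--Schwarz inequality, this contribution is at most $C\theta^{-1}(DB)^{1/2}(\mu/\rho^{2}+K)^{1/2}$. By \eqref{B}, its integral over $I_{1}$ is at most a constant times
\begin{equation}\label{e2}
\theta^{-1}(D\Lambda\rho\mu)^{1/2}(\Lambda\mu)^{1/2}=\eps^{1/4}\Lambda^{2}\rho\mu.
\end{equation}

At a regular time, the slices which are not blocked correspond to a subset of $\{|y_{d}|\leq D\}\subset\R^{d-1}$ of measure $\mathcal{O}(\eps^{d-1}\ell^{d-2}D)=\mathcal{O}(\eps D^{d-1})$. This set is empty if $d=2$. If $d\geq 3$, the Sobolev inequality and \eqref{V} give $\|\nu_{2}\|_{(d-1)/(d-2)}\lesssim B$, so by H\"{o}lder's inequality the set contributes $\mathcal{O}(\eps^{1/(d-1)}B)$ to $V_{2}$.

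The times which are not regular have measure at most $\eps\ell^{2}=\eps\Lambda^{4}\rho^{2}$, and for them we use $V_{2}\lesssim B$. By \eqref{B}, these last two contributions to $\int_{I_{1}}V_{2}$ total at most a constant times
\begin{equation}\label{e3}
\left(\eps^{1/(d-1)}\Lambda+\eps^{1/2}\Lambda^{5/2}\right)\rho\mu.
\end{equation}
Since $\eps=\Lambda^{-30d}$, each of \eqref{e1}, \eqref{e2} and \eqref{e3} is $\mathcal{O}(\Lambda^{-4}\rho\mu)$. This proves \eqref{flux}.
\end{proof}

\section{The Scaling Regime $L(t)=t^{1/2}$}\label{sec:scaling}

We recall the inequality of \textsc{Harris} \cite{Har}: bounded nondecreasing functions of a countable family of independent real random variables are nonnegatively correlated. By the comparison principle, $u(x,t)$ is nondecreasing in every $\xi_{k}$. In particular,
\begin{equation}\label{pos}
\E\,[u(x,t)u(x',t)]\geq 0\qquad\text{for all}\quad x,x'\in\R^{d},
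\end{equation}
so that $\cC\geq 0$. The law of $u$ is invariant under translations by $\Z^{d}$, under $G$, and under $u\mapsto-u$.

\subsection{Large Domains}
We now assemble the results of the last two sections.

\begin{prop}\label{prop:pure}
There exist $\gamma_{1}=\gamma_{1}(d)$ and a deterministic set $\cE_{T}\subset[T,2T]$ of measure $\mathcal{O}(T\Lambda^{-4})$ such that, for every $t_{0}\in[T,2T]\setminus\cE_{T}$,
\begin{equation*}
\Prob\left(u(\cdot,t_{0})\geq 1-T^{-d}\ \text{ on }\ B_{\rho-1}\right)\geq\Lambda^{-\gamma_{1}}.
\end{equation*}
\end{prop}
\begin{proof}
Let $m$ and $K$ be formed with the weight $\phi_{0}$, and put $\widehat{m}:=m+T^{-N}$. Let $\mathcal{G}(t_{0})$ be the event
\begin{equation*}
\int_{I}K\leq\tfrac{1}{2}\eta^{2}\ell^{-2}\int_{I}\widehat{m},\qquad\text{where}\quad I=[t_{0}-\ell^{2},t_{0}].
\end{equation*}
We first show that, on $\cS_{T}$, it fails only for a set of $t_{0}\in[T,2T]$ of measure $\mathcal{O}(T\Lambda^{-4})$.

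By \eqref{gronwall}, the function $t/T-\log\widehat{m}(t)$ is nondecreasing. Its total increase on $[T,2T]$ is $\mathcal{O}(\Lambda)$, because $T^{-N}\leq\widehat{m}\lesssim T^{d/2}$. Divide $[T,2T]$ into $\lceil\Lambda^{5}\rceil$ equal intervals, and discard the $\mathcal{O}(\Lambda)$ intervals on which the increase exceeds $1$. On each remaining interval $\widehat{m}$ is constant up to a bounded factor, and $\int K/\widehat{m}\,dt\lesssim\Lambda$ by proposition \ref{prop:curv}. The sum of these integrals is $\mathcal{O}(\Lambda^{6})$.

Outside a set of $t_{0}$ of measure $\mathcal{O}(T\Lambda^{-4}+\Lambda^{5}\ell^{2})=\mathcal{O}(T\Lambda^{-4})$, the interval $I$ lies inside one remaining interval. Failure of $\mathcal{G}(t_{0})$ then implies $\int_{I}K/\widehat{m}\gtrsim\eta^{2}$. By Fubini's theorem, this happens on a set of measure $\mathcal{O}(\ell^{2}\Lambda^{6}\eta^{-2})=\mathcal{O}(T\Lambda^{-4})$, as claimed. A second application of Fubini's theorem shows that
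\begin{equation*}
\cE_{T}:=\left\{t_{0}\in[T,2T]\,:\,\Prob\big(\cS_{T}\setminus\mathcal{G}(t_{0})\big)>\tfrac{1}{4}\right\}
\end{equation*}
has measure $\mathcal{O}(T\Lambda^{-4})$.

Fix $t_{0}\notin\cE_{T}$, and let $\mathcal{P}$ be the event $\int_{B_{\rho}}e(\cdot,t_{0})\leq T^{1-N}$. Suppose that $\Prob(\mathcal{P})<\frac{1}{2}$. Then $\mathcal{G}(t_{0})\setminus\mathcal{P}$ has probability at least $\frac{1}{5}$. On this event \eqref{gronwall} gives $m\gtrsim T^{1-N}$ throughout $I$, so $\widehat{m}\leq 2m$ there and \eqref{flat} holds. By proposition \ref{prop:wall}, some deterministic $(x_{0},\bn)\in\mathcal{F}$ carries a wall with probability at least $\frac{1}{5}\Lambda^{-\gamma_{0}}$. By invariance, the same is true of $(0,g\bn)$ for each $g\in G$.

These events are increasing in $(\xi_{k})$. They are measurable, because being blocked is an open condition on the data, the slice and the time. Harris' inequality and proposition \ref{prop:corner} now give
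\begin{equation*}
\Prob(\mathcal{P})\geq\left(\tfrac{1}{5}\Lambda^{-\gamma_{0}}\right)^{|G|}-T^{-1}.
\end{equation*}
This bound is also true if $\Prob(\mathcal{P})\geq\frac{1}{2}$.

On $\mathcal{P}$, the last estimate in \eqref{basic} gives $1-|u|\leq p\leq T^{-d}$ on $B_{\rho-1}$. In particular $u$ has one sign on this ball, and by symmetry the two signs are equally likely.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:growth}]
Let $\cE$ be the union of the sets $\cE_{T}$ over all large $T\in\{2^{n}\,:\,n\in\mathbb{N}\}$. Then \eqref{balls} follows from proposition \ref{prop:pure} and \eqref{params}. For $t\in[T,2T]\setminus\cE_{T}$, the same proposition and \eqref{pos} give
\begin{equation*}
\rho^{2d}\Lambda^{-\gamma_{1}}\lesssim\E\left(\int_{B_{\rho-1}}u\right)^{2}\leq\int_{B_{\rho-1}}\int\E\,[u(x,t)u(x+r,t)]\,dr\,dx\lesssim\rho^{d}\langle u^{2}\rangle L(t)^{d}.
\end{equation*}
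As $\langle u^{2}\rangle\leq 1$, this proves \eqref{length} for $\gamma=\gamma(d)$ large enough.
\end{proof}

\subsection{Local Ordering}
The curvature estimate alone suffices for our second theorem.

\begin{proof}[Proof of theorem \ref{thm:order}]
The average $\langle\cdot\rangle$ of the divergence of a smooth, bounded, $\Z^{d}$-stationary field is zero. Thus $\langle e\rangle$ is nonincreasing, by \eqref{energy}. We take expectations in proposition \ref{prop:curv} with the weight $\phi_{0}$, using $\kappa\lesssim 1$ outside $\cS_{T}$. This gives $\int_{T/2}^{T}\langle\kappa\rangle\,dt\lesssim\Lambda$, so we may fix $t\in[T/2,T]$ at which $\langle\kappa\rangle\lesssim\Lambda/T$.

For $0\leq z\leq\Lambda/10$ let $P_{z}(s):=\int_{s-z}^{s}\cosh^{-4}$, and note that $P_{z}(s)\leq\Lambda T^{2/5}p^{2}$. The identity $\langle\dv(P_{z}(s)\nabla s)\rangle=0$ reads
\begin{equation*}
\langle p^{2}|\nabla s|^{2}\rangle=\langle\cosh^{-4}(s-z)|\nabla s|^{2}\rangle-\langle P_{z}(s)\Delta s\rangle.
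\end{equation*}
We average over $z$ and use $e=p^{2}|\nabla s|^{2}+\frac{1}{2}p^{2}q$ to find
\begin{equation*}
\langle e(\cdot,T)\rangle\leq\langle e(\cdot,t)\rangle\lesssim\Lambda^{-1}+\Lambda T^{2/5}\langle\kappa\rangle^{1/2}\lesssim\Lambda^{-1}.
\end{equation*}

The function $W(u):=u-u^{3}/3$ satisfies $|\nabla W(u)|\leq e$, and $|u-u'|^{2}\lesssim|W(u)-W(u')|$ on $[-1,1]$. Hence $\langle|u(\cdot+r)-u|^{2}\rangle\lesssim|r|\langle e\rangle$. Since $\langle u^{2}\rangle=1-\langle p\rangle\rightarrow 1$, the bound on $1-\cC$ follows.

Finally, suppose that with positive probability some $x$ has $\limsup_{t}u(x,t)<1$. As $\nabla u$ is bounded, we may restrict to rational $x$. This event is invariant under $\Z^{d}$, so it has probability one by ergodicity. By symmetry there is also, almost surely, a point $x'$ with $\liminf_{t}u(x',t)>-1$. At all large times the segment from $x$ to $x'$ then contains a point where $|u|$ is bounded away from $1$. By \eqref{basic}, $\liminf_{t}\int_{B_{n}}e>0$ for some random integer $n$. But Fatou's lemma and $\langle e\rangle\rightarrow 0$ show that this lower limit vanishes almost surely for every $n$. This contradiction, together with symmetry, completes the proof.
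\end{proof}

\section{Biased Data: The Selection of a Phase}\label{sec:bias}

Proposition \ref{prop:pure} produces large nematic domains with probability at least $\Lambda^{-\gamma_{1}}$. We show that any bias multiplies the odds of such an event by a positive power of $T$.

\subsection{An Influence Inequality}
Let $(U_{k})_{k\in\Z^{d}}$ be independent and uniform on $[0,1]$. For a nondecreasing function $f$ of these variables with values in $[0,1]$, define the influences
\begin{equation*}
\mathcal{I}_{k}(f):=\E\left[f|_{U_{k}=1}-f|_{U_{k}=0}\right].
\end{equation*}
We need a real-valued form of the inequality of \textsc{Bourgain, Kahn, Kalai, Katznelson and Linial} \cite{BKKKL}. We obtain it from a theorem of \textsc{Talagrand} \cite{Tal} by their device of binary expansion.

\begin{lem}\label{lem:infl}
If $\sup_{k}\mathcal{I}_{k}(f)\leq\iota<1$, then $\sum_{k}\mathcal{I}_{k}(f)\geq c\log(1/\iota)\Var f$.
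\end{lem}
\begin{proof}
For a function $f$ on $\{0,1\}^{n}$ with the uniform measure, let $\Delta_{j}f$ be the change in $f$ when the $j$-th coordinate is flipped. Theorem 1.5 of \cite{Tal} states that
\begin{equation*}
\Var f\leq C\sum_{j}\frac{\|\Delta_{j}f\|_{2}^{2}}{1+\log(\|\Delta_{j}f\|_{2}/\|\Delta_{j}f\|_{1})}
\end{equation*}
with a universal constant. Each summand is increasing in $\|\Delta_{j}f\|_{2}$ on the range $\|\Delta_{j}f\|_{2}\geq\|\Delta_{j}f\|_{1}$. When $0\leq f\leq 1$ we have $\|\Delta_{j}f\|_{2}^{2}\leq\|\Delta_{j}f\|_{1}$, and therefore
\begin{equation*}
\Var f\lesssim\sum_{j}\frac{\|\Delta_{j}f\|_{1}}{1+\log(1/\|\Delta_{j}f\|_{1})}.
\end{equation*}
This extends to countably many coordinates by martingale convergence, since conditioning does not increase $\|\Delta_{j}f\|_{1}$. We apply it to the binary digits of the $U_{k}$. For nondecreasing $g$ on $[0,1]$,
\begin{equation*}
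\int_{0}^{1-2^{-j}}\big(g(z+2^{-j})-g(z)\big)\,dz\leq 2^{-j}\big(g(1)-g(0)\big).
\end{equation*}
Thus the $j$-th digit of $U_{k}$ has $\|\Delta f\|_{1}\leq 2^{1-j}\mathcal{I}_{k}(f)$. Summing over $j\geq 1$ and $k$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bias}}
Let $\mathsf{q}:[0,1]\rightarrow[-\bar{\xi},\bar{\xi}]$ be the quantile function of $\xi_{0}$, extended by the value $\bar{\xi}$ on $(1,\infty)$. It is Lipschitz, because the density is bounded below. We may assume that $\xi_{k}=\mathsf{q}(U_{k})$. For $\delta\geq 0$, let $v^{\delta}$ solve \eqref{AC} with the initial values $\mathsf{q}(U_{k}+\delta)$. The results of section \ref{sec:prelim} apply to $v^{\delta}$, and $v^{0}$ is the unbiased solution. We fix $\delta_{0}\in(0,1]$ with $\delta_{0}\operatorname{Lip}(\mathsf{q})\leq h$, so that $u\geq v^{\delta_{0}}$.

\subsubsection*{An observable with small influences}
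Choose $t_{0}\in[T,2T]\setminus\cE_{T}$ and put $R:=\rho/4$. Let $\psi:\R\rightarrow[0,1]$ be nondecreasing and Lipschitz, with $\psi(1-2T^{-d})=0$ and $\psi(1-T^{-d})=1$. Define
\begin{equation*}
X_{j}:=\psi\Big(\inf_{B(j,2R)}v^{\delta}(\cdot,t_{0})\Big),\qquad Y:=\frac{1}{\#(\Z^{d}\cap B_{R})}\sum_{j\in\Z^{d}\cap B_{R}}X_{j}.
\end{equation*}
When $\delta=0$, proposition \ref{prop:pure} gives $\Prob(Y=1)\geq\Lambda^{-\gamma_{1}}$. For any $\delta$, the event $Y>0$ implies that $v^{\delta}(\cdot,t_{0})\geq 1-2T^{-d}$ on $B_{R}$.

By \eqref{gauss}, $X_{j}$ and $Y$ are nondecreasing functions of the variables $U_{k}+\delta$, with Lipschitz constants which are summable over $k$. For any such function $f$, the expectation $\E f$ is an average over $[\delta,1+\delta]^{\Z^{d}}$, and so
\begin{equation}\label{russo}
\frac{d}{d\delta}\E f=\sum_{k}\mathcal{I}_{k}(f).
\end{equation}
As in \textsc{Friedgut and Kalai} \cite{FK}, symmetry makes the individual influences small. Indeed $\mathcal{I}_{k}(X_{j})=\mathcal{I}_{k-j}(X_{0})$, whence
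\begin{equation*}
\sup_{k}\mathcal{I}_{k}(Y)\lesssim R^{-d}\,\frac{d}{d\delta}\E X_{0}.
\end{equation*}
The function $\E X_{0}$ is nondecreasing in $\delta$ with values in $[0,1]$. Its derivative is therefore at most $R^{1/2}$ outside a set $\mathcal{B}$ of values of $\delta$ of measure at most $R^{-1/2}$. Since $d\geq 2$, we have $\sup_{k}\mathcal{I}_{k}(Y)\lesssim R^{-3/2}$ for $\delta\notin\mathcal{B}$.

\subsubsection*{A sharp threshold}
Let $\varsigma(z):=(1+\exp(-z))^{-1}$, so that $\varsigma'=\varsigma(1-\varsigma)$. For $0\leq\delta\leq\delta_{0}$ set
\begin{equation*}
f:=\varsigma\left(R\left(Y-\frac{3}{4}+\frac{\delta}{2\delta_{0}}\right)\right),\qquad M(\delta):=\E f.
\end{equation*}
The function $M$ is Lipschitz and nondecreasing. For $\delta\notin\mathcal{B}$ we have $\sup_{k}\mathcal{I}_{k}(f)\lesssim R^{-1/2}$, so \eqref{russo} and lemma \ref{lem:infl} yield
\begin{equation*}
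M'=\sum_{k}\mathcal{I}_{k}(f)+\frac{R}{2\delta_{0}}\E[f(1-f)]\geq c\Lambda\big(\Var f+\E[f(1-f)]\big)=c\Lambda M(1-M).
\end{equation*}
Hence $\log(M/(1-M))$ increases by at least $c\Lambda\delta_{0}/2$ on $[0,\delta_{0}]$. At $\delta=0$ we have $M\geq\frac{1}{2}\Prob(Y=1)\geq\frac{1}{2}\Lambda^{-\gamma_{1}}$. At $\delta=\delta_{0}$ we have $\Prob(Y=0)\leq 2(1-M)$. We conclude that, for some $\alpha>0$ and all large $T$,
\begin{equation*}
\Prob\left(v^{\delta_{0}}(\cdot,t_{0})\geq 1-2T^{-d}\ \text{ on }\ B_{R}\right)\geq 1-T^{-2\alpha}.
\end{equation*}

\subsubsection*{Persistence}
The ball $B_{\Lambda^{2}\sqrt{T}}$ is covered by $\Lambda^{C}$ lattice translates of $B_{R}$. Thus, with probability at least $1-T^{-\alpha}$, we have $v^{\delta_{0}}(\cdot,t_{0})\geq 1-2T^{-d}$ on this larger ball. On that event, \eqref{basic} shows that the energy of $v^{\delta_{0}}$ with weight $\phi_{0}$ satisfies
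\begin{equation*}
m(t_{0})\lesssim T^{\frac{d}{2}-2d}\leq T^{-3}.
\end{equation*}
By \eqref{gronwall}, $m\lesssim T^{-3}$ up to time $4T$. By \eqref{basic} again, $1-|v^{\delta_{0}}|\lesssim T^{-3/2}$ for $|x|\leq 2\sqrt{T}$ and $t_{0}\leq t\leq 4T$. By continuity $v^{\delta_{0}}$ remains positive there. Hence
\begin{equation*}
u(x,t)\geq v^{\delta_{0}}(x,t)\geq 1-t^{-1}\qquad\text{for}\quad 2T\leq t\leq 4T,\quad|x|\leq t^{\frac{1}{2}}.
\end{equation*}
Summing the probabilities of failure over dyadic values of $T$ proves the estimate in the theorem. Comparison with a spatially constant solution gives $\limsup_{t}\sup_{x}u\leq 1$, so almost surely $u\rightarrow 1$ locally uniformly. The case $h<0$ follows by symmetry. \qed

\section{Closing Remarks}

Theorem \ref{thm:growth} establishes, with the predicted exponent, the side of the growth law which no deterministic argument can reach. It does not establish the full scaling hypothesis. We have not proved a matching upper bound for $L(t)$, nor the convergence of $\cC(t^{1/2}r,t)$. The decay of the energy density in theorem \ref{thm:order} is far slower than the expected $t^{-1/2}$, because our argument does not rule out that some of the volume outside the large domains is filled with closely spaced flat interfaces. We expect that the logarithms and the exceptional times in theorem \ref{thm:growth} can be removed.

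The comparison principle is used in lemma \ref{lem:sens}, through Harris' inequality, and in the sharp threshold argument. It is not available for the full Q-tensor system, in which the director varies and disclination lines take part in the coarsening. A lower bound for that system would require a replacement for each of its first two uses.

\end{document}
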